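# The Krein–Milman theorem is equivalent to the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bell and Fremlin proved in 1972 that the Krein–Milman theorem and the Boolean prime ideal theorem together imply the axiom of choice. We show that in ZF the Krein–Milman theorem alone implies it. From each linearly ordered set we construct a compact convex set that has an extreme point exactly when the given set can be well-ordered. In set theory with atoms, we place the Krein–Milman theorem strictly between multiple choice and the well-orderability of linearly ordered sets, and we show that its version for convex-compact sets is equivalent to choice. Finally, the existence of extreme points of closed bounded convex sets in Hilbert spaces is equivalent to dependent choice.

## 1. Introduction

Vector spaces are real, and locally convex spaces are Hausdorff. ZFA is ZF with atoms allowed. A convex set is *convex-compact* if every family of relatively closed convex subsets with the finite intersection property has nonempty intersection. We consider the following statements.

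- **KM.** Every nonempty compact convex subset of a locally convex space has an extreme point (Form 65 of [7]).
- **VKM.** The same holds for nonempty convex-compact convex sets (Form 286 of [7]).
- **MC.** For every family of nonempty sets, some function assigns to each member a nonempty finite subset of it.
- **LW.** Every linearly ordered set can be well-ordered.
- $\mathbf{AC}^{\mathrm{fin}}_{\mathrm{WO}}$. Every well-ordered family of nonempty finite sets has a choice function.

AC, DC, BPI and HB denote the axiom of choice, dependent choice, the Boolean prime ideal theorem and the Hahn–Banach theorem. $\mathrm{DC}_{\mathbb R}$ is dependent choice for relations on $\mathbb R$.

### Previous results

Bell and Jellett [2] proved that HB + VKM implies BPI. Bell and Fremlin [1] proved that AC holds if the dual unit ball of every normed space has an extreme point. Since BPI makes these balls weak\* compact, they obtained

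$$\mathrm{BPI}+\mathrm{KM}\iff \mathrm{AC}\iff \mathrm{HB}+\mathrm{VKM}.$$

In the other direction, Pincus [12] showed that HB + KM does not imply AC in ZFA. Morillon [11] generalized this by proving in ZFA that MC implies KM. These results do not separate KM from AC in ZF, where MC is equivalent to AC. To my knowledge, it has remained open since [1] whether KM, or even HB + KM, implies AC in ZF.

### New results

**Theorem A (ZF).** *The following are equivalent.*

1. *AC.*
2. *KM.*
3. *If the dual unit ball of a normed space is weak\* compact, then it has an extreme point.*

The usual form of the Krein–Milman theorem, that a compact convex set is the closed convex hull of its extreme points, is therefore also equivalent to AC. In particular, it implies HB and BPI in ZF.

By Pincus's result, Theorem A fails in ZFA. There we weaken BPI in the first Bell–Fremlin equivalence and remove HB from the second.

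**Theorem B (ZFA).** $\ \mathrm{AC}^{\mathrm{fin}}_{\mathrm{WO}}+\mathrm{KM}\iff\mathrm{AC}\iff\mathrm{VKM}$.

**Theorem C.** *In ZFA, KM implies LW. If ZF is consistent, neither implication in*

$$\mathrm{MC}\Longrightarrow\mathrm{KM}\Longrightarrow\mathrm{LW}$$

*reverses in ZFA, and even HB + KM does not imply MC.*

**Theorem D (ZF).**

1. *DC holds if and only if every nonempty closed bounded convex subset of every Hilbert space has an extreme point.*
2. *$\mathrm{DC}_{\mathbb R}$ holds if and only if every nonempty weakly compact convex subset of $\ell^2(\mathbb R)$ has an extreme point.*

Here $\ell^2(\mathbb R)$ is the space of square-summable families indexed by $\mathbb R$.

### Method

A related coding appears in Yoshinobu's work [13] on maximal convex subsets. He realizes a family of finite sets as simplices spanned by unit vectors, so that a geometric maximality principle produces a maximal combinatorial object [13, Theorem 2.5 and Lemma 8.2]. He also builds convex objects along a transfinite filtration, with finite choices settled by a linear order [13, §§4–5].

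Our coding uses extreme points. The difficulty is that the coding set must be compact without any use of choice. We code the finite partial matchings between a set $A$ and a large ordinal, allowing signs. This gives a set of matrices whose rows and columns lie in $\ell^1$ unit balls. The column constraints force an extreme point to exhaust $A$. The rows are well-ordered, so compactness follows from a transfinite recursion that needs only finite choices.

The use of $\ell^1$ balls to encode choices goes back to [1]. For linearly ordered $A$, the compactness we need also follows from Morillon's theorem on $\ell^1$ balls [10] and the theorem on well-ordered products in [9, 5]. We give a direct proof under a weaker hypothesis. The last step is Rubin's theorem on power sets of ordinals, which also concludes Guo's recent solution of the basis problem over a fixed field [6].

## 2. Preliminaries

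Unless stated otherwise we work in ZFA, so the results also hold in ZF.

Compactness means that every open cover has a finite subcover. Without choice, this is equivalent to every filter having a cluster point. Filters are proper.

The space $\mathbb R^I$ carries the product topology and has unit vectors $e_i$. The sum of a family of nonnegative reals is the supremum of its finite subsums. If $\sum_i|x_i|\le1$, then $|x_i|\ge 1/m$ for at most $m$ indices $i$. A point $x$ of a convex set $K$ is extreme if and only if $x\pm v\in K$ implies $v=0$.

Call a set *almost well-orderable* if it is the union of an ordinal-indexed family of finite sets. Call a set *tame* if all its almost well-orderable subsets are well-orderable.

**Lemma 2.1.**

1. Every linearly orderable set is tame.
2. Under $\mathrm{AC}^{\mathrm{fin}}_{\mathrm{WO}}$, every set is tame.
3. If $A$ is tame and $\kappa$ is an ordinal, then $\kappa\times A$ is tame.

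*Proof.* Let $J=\bigcup_{\xi<\theta}F_\xi$ with each $F_\xi$ finite. In cases 1 and 2 we can choose linear orders on all the $F_\xi$ simultaneously. Order the points of $J$ first by the least $\xi$ for which they belong to $F_\xi$, and then by the order of that $F_\xi$. This is a well-order.

For 3, let $J\subseteq\kappa\times A$ be almost well-orderable. Its projection $A'$ to $A$ is almost well-orderable, hence well-orderable, and $J\subseteq\kappa\times A'$. ∎

## 3. Products of $\ell^1$ balls

The next lemma extracts a canonical finite set from a filter.

**Lemma 3.1.** Let $\mathcal F$ be a filter on $X$, let $n<\omega$, and let $s$ assign to each $x\in X$ a subset $s(x)\subseteq I$ with at most $n$ elements. Call a finite set $R\subseteq I$ *admissible* if

> for every $F\in\mathcal F$ and every finite $T\subseteq I\setminus R$, there is $x\in F$ with $s(x)\cap T=\emptyset$.

Then admissible sets exist, and only finitely many have the least possible cardinality. The union $R(\mathcal F,s)$ of those of least cardinality is admissible.

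*Proof.* For finite $R$, put $Y_R=\{x:R\subseteq s(x)\}$. Call a subset of $X$ *positive* if it meets every member of $\mathcal F$. The set $Y_\emptyset=X$ is positive, and $Y_R=\emptyset$ when $|R|>n$. Take $R$ of largest cardinality with $Y_R$ positive. For $i\notin R$, the set $Y_{R\cup\{i\}}$ is not positive, so its complement belongs to $\mathcal F$. Given $F\in\mathcal F$ and a finite $T\subseteq I\setminus R$, there is therefore a point

$$x\in Y_R\cap F\cap\bigcap_{i\in T}\bigl(X\setminus Y_{R\cup\{i\}}\bigr).$$

It satisfies $s(x)\cap T=\emptyset$. Thus $R$ is admissible.

Let $k$ be the least cardinality of an admissible set, and let $\mathcal M$ be the family of admissible sets of cardinality $k$. Suppose that $\mathcal M$ is infinite. For finite $Q$, put $\mathcal M_Q=\{R\in\mathcal M:Q\subseteq R\}$. This family is infinite for $Q=\emptyset$ and has at most one member when $|Q|\ge k$. Take $Q$ of largest cardinality with $\mathcal M_Q$ infinite. Then $|Q|<k$.

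Let $T\subseteq I\setminus Q$ be finite. The family $\bigcup_{i\in T}\mathcal M_{Q\cup\{i\}}$ is finite, so some $R\in\mathcal M_Q$ is disjoint from $T$. Since $R$ is admissible, every $F\in\mathcal F$ contains an $x$ with $s(x)\cap T=\emptyset$. Hence $Q$ is admissible, contradicting $|Q|<k$.

So $\mathcal M$ is finite. Its union is admissible, because a finite superset of an admissible set is admissible. ∎

Let $(I_\alpha)_{\alpha<\kappa}$ be an ordinal-indexed family of pairwise disjoint sets, called *blocks*, with union $I$. Put

$$P=\Bigl\{x\in\mathbb R^I:\ \sum_{i\in I_\alpha}|x_i|\le1\ \text{ for all }\alpha<\kappa\Bigr\}.\tag{1}$$

This set is convex and contains $0$. It is closed, because it is defined by non-strict inequalities on finite subsums.

**Proposition 3.2.** If $I$ is tame, then $P$ is compact.

*Proof.* Let $\mathcal F$ be a filter on $P$. It suffices to extend $\mathcal F$ to a filter along which every coordinate converges. Such a filter converges in $\mathbb R^I$. Its limit lies in the closed set $P$ and is a cluster point of $\mathcal F$.

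*Step 1: the coordinates outside a well-orderable set.* Enumerate $\kappa\times\{1,2,\dots\}$ as $(\alpha_\xi,m_\xi)_{\xi<\theta}$, and put

$$s_\xi(x)=\{i\in I_{\alpha_\xi}:|x_i|\ge1/m_\xi\}\qquad(x\in P).$$

Then $|s_\xi(x)|\le m_\xi$.

Define increasing filters $(\mathcal F_\xi)_{\xi\le\theta}$ by recursion, starting with $\mathcal F_0=\mathcal F$ and taking unions at limits. Given $\mathcal F_\xi$, let $R_\xi=R(\mathcal F_\xi,s_\xi)$. Let $\mathcal F_{\xi+1}$ be generated by $\mathcal F_\xi$ and the sets

$$\{x\in P:i\notin s_\xi(x)\}\qquad(i\in I\setminus R_\xi).$$

Admissibility of $R_\xi$ says exactly that this filter is proper. The recursion makes no choices.

The set $J=\bigcup_{\xi<\theta}R_\xi$ is almost well-orderable, hence well-orderable. If $i\notin J$, then $\{x:|x_i|<1/m\}\in\mathcal F_\theta$ for every $m\ge1$. So the coordinate $x_i$ converges to $0$ along $\mathcal F_\theta$.

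*Step 2: the remaining coordinates.* Enumerate $J$ as $(j_\eta)_{\eta<\lambda}$. Define increasing filters $(\mathcal G_\eta)_{\eta\le\lambda}$, starting with $\mathcal G_0=\mathcal F_\theta$ and taking unions at limits. Given $\mathcal G_\eta$, the closed set

$$\bigcap_{G\in\mathcal G_\eta}\overline{\{x_{j_\eta}:x\in G\}}$$

is nonempty, because $[-1,1]$ is compact in ZF. Let $c_\eta$ be its least element. The sets $\{x\in P:|x_{j_\eta}-c_\eta|<\varepsilon\}$, for $\varepsilon>0$, form a chain, and each meets every member of $\mathcal G_\eta$. Let $\mathcal G_{\eta+1}$ be the filter they generate together with $\mathcal G_\eta$.

Every coordinate converges along $\mathcal G_\lambda$. ∎

## 4. Proof of Theorem A

Let $A$ be a set, and write $[A]^{<\omega}$ for the set of its finite subsets. By Hartogs's theorem, there is a least ordinal $\kappa$ that does not inject into $[A]^{<\omega}\times\omega$. Define

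$$M(A)=\Bigl\{x\in\mathbb R^{\kappa\times A}:\ \sum_{a\in A}|x_{\alpha a}|\le1\ \ (\alpha<\kappa),\quad \sum_{\alpha<\kappa}|x_{\alpha a}|\le1\ \ (a\in A)\Bigr\}.$$

We regard its elements as matrices, with rows indexed by $\kappa$ and columns indexed by $A$. The set $M(A)$ contains $0$. It is a closed convex subset of the set $P$ in (1) with blocks $\{\alpha\}\times A$.

**Lemma 4.1.** If $M(A)$ has an extreme point, then $A$ is almost well-orderable.

*Proof.* We first show that every $x\in M(A)$ has a zero row. Suppose that every row of $x$ is nonzero. For each $\alpha$, the maximum $r_\alpha=\max_a|x_{\alpha a}|$ then exists and is positive, and

$$F_\alpha=\{a:|x_{\alpha a}|=r_\alpha\}$$

is finite and nonempty. Linearly order $\kappa$ by letting $\beta\prec\alpha$ if either $r_\beta>r_\alpha$, or $r_\beta=r_\alpha$ and $\beta<\alpha$. Put

$$D_\alpha=\{\beta\prec\alpha:F_\beta=F_\alpha\}.$$

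For $a\in F_\alpha$, each $\beta\in D_\alpha$ contributes at least $r_\alpha$ to the sum of absolute values in column $a$. Hence $D_\alpha$ is finite. If $\beta\prec\alpha$ and $F_\beta=F_\alpha$, then $D_\beta\subsetneq D_\alpha$. Therefore

$$\alpha\longmapsto(F_\alpha,|D_\alpha|)$$

injects $\kappa$ into $[A]^{<\omega}\times\omega$, a contradiction.

Now let $x$ be extreme, and let $\alpha_0$ index a zero row. If some column $a_0$ were zero, then $x\pm e_{(\alpha_0,a_0)}$ would both belong to $M(A)$. So every column is nonzero, and

$$A=\bigcup_{\alpha<\kappa,\ m\ge1}\{a:|x_{\alpha a}|\ge1/m\}.$$

This is a well-ordered union of finite sets. ∎

**Proposition 4.2.** Let $A$ be tame, for example linearly orderable. Then $M(A)$ is compact, and it has an extreme point if and only if $A$ is well-orderable.

*Proof.* Compactness follows from Lemma 2.1 and Proposition 3.2. If $M(A)$ has an extreme point, then $A$ is well-orderable by Lemma 4.1 and tameness.

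Conversely, suppose that $A$ is well-orderable. Since $\kappa$ does not inject into $A$, there is an injection $j:A\to\kappa$. The matrix with entries $1$ at the positions $(j(a),a)$ and $0$ elsewhere belongs to $M(A)$. It is extreme, because each of its columns is an extreme point of the unit ball of $\ell^1(\kappa)$. ∎

For example, if $\mathbb R$ cannot be well-ordered, then $M(\mathbb R)$ is a nonempty compact convex set with no extreme point.

**Lemma 4.3.** $M(A)$ is the dual unit ball of a normed space, and its topology is the weak\* topology.

*Proof.* Put $I=\kappa\times A$. On the space $E$ of finitely supported vectors in $\mathbb R^I$, define

$$\|u\|=\sup_{x\in M(A)}\sum_i u_ix_i.$$

The set $M(A)$ is symmetric, contains every $e_i$, and lies in $[-1,1]^I$. So this is a norm, with $\sup_i|u_i|\le\|u\|\le\sum_i|u_i|$. The algebraic dual of $E$ is $\mathbb R^I$, and pointwise convergence on $E$ gives the product topology.

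By definition, $M(A)$ lies in the dual unit ball. If $u$ has entries $\pm1$ on a finite part of one row or one column, and is zero elsewhere, then $\|u\|\le1$. Testing against these vectors shows that the dual unit ball lies in $M(A)$. ∎

**Proof of Theorem A.** The implication 1 ⇒ 2 is the classical theorem, and 2 ⇒ 3 is immediate.

Assume 3. By Proposition 4.2 and Lemma 4.3, every linearly ordered set can be well-ordered. The power set of an ordinal is linearly ordered lexicographically, so it can be well-ordered. H. Rubin's theorem [8, Theorem 9.1] states that, in ZF, AC holds if the power set of every well-ordered set can be well-ordered. ∎

## 5. Proof of Theorem B

We need two more facts about the set $P$ in (1). Neither assumes tameness.

**Lemma 5.1.** $P$ is convex-compact.

*Proof.* Let $\mathcal C$ be a family of closed convex subsets of $P$ with the finite intersection property. Let $\mathcal B_0$ consist of $P$ and the finite intersections of members of $\mathcal C$. We define increasing filter bases $(\mathcal B_\alpha)_{\alpha\le\kappa}$ consisting of nonempty convex sets, taking unions at limits.

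The function $q_\alpha(x)=\sum_{i\in I_\alpha}x_i^2$ is convex on $P$ and takes values in $[0,1]$. Given $\mathcal B_\alpha$, put

$$d_\alpha=\sup_{B\in\mathcal B_\alpha}\ \inf_{x\in B}q_\alpha(x).$$

Obtain $\mathcal B_{\alpha+1}$ by adjoining the sets

$$B_\varepsilon=\{x\in B:q_\alpha(x)<d_\alpha+\varepsilon\}\qquad(B\in\mathcal B_\alpha,\ \varepsilon>0).$$

These sets are nonempty and convex, and $\mathcal B_{\alpha+1}$ is again a filter base.

Given $\varepsilon>0$, take $B\in\mathcal B_\alpha$ with $\inf_Bq_\alpha>d_\alpha-\varepsilon$. For $x,y\in B_\varepsilon$, the parallelogram law gives

$$\sum_{i\in I_\alpha}(x_i-y_i)^2=2q_\alpha(x)+2q_\alpha(y)-4q_\alpha\Bigl(\frac{x+y}2\Bigr)<8\varepsilon .$$

Thus every coordinate in $I_\alpha$ is Cauchy, hence convergent, along $\mathcal B_{\alpha+1}$. It follows that $\mathcal B_\kappa$ converges in $\mathbb R^I$. Its limit belongs to every member of $\mathcal C$, since these sets are closed. ∎

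**Lemma 5.2** (compare [1]). If all blocks are nonempty, then an extreme point $x$ of $P$ has exactly one nonzero coordinate in each block.

*Proof.* If $x$ vanishes on $I_\alpha$, then $x\pm e_i\in P$ for any $i\in I_\alpha$. If $x_i,x_j\neq0$ for distinct $i,j\in I_\alpha$, then

$$x\pm\varepsilon\bigl(\operatorname{sgn}(x_i)e_i-\operatorname{sgn}(x_j)e_j\bigr)\in P$$

for $\varepsilon=\min(|x_i|,|x_j|)$. Both cases contradict extremality. ∎

**Proof of Theorem B.** AC implies VKM by the classical argument. Zorn's lemma gives a minimal nonempty relatively closed convex face. By convex-compactness, each continuous linear functional attains its supremum on this face, and so is constant on it. The face is therefore a single point. AC also implies KM and $\mathrm{AC}^{\mathrm{fin}}_{\mathrm{WO}}$.

Under $\mathrm{AC}^{\mathrm{fin}}_{\mathrm{WO}}$ every set is tame. If KM also holds, every set is well-orderable by Proposition 4.2.

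Now assume VKM. By Lemmas 5.1 and 5.2, applied to disjoint copies of the given sets, every well-ordered family of nonempty sets has a choice function. Hence every set $A$ is tame. The set $M(A)$ is convex-compact, being a closed convex subset of a set of the form (1). So it has an extreme point, and $A$ is well-orderable by Proposition 4.2. ∎

## 6. Proof of Theorem C

Proposition 4.2 shows that KM implies LW in ZFA. The implication MC ⇒ KM is [11, Theorem 2].

For the two separations we use permutation models, as in [8, Chapter 4]. A set in such a model is well-orderable there if and only if some subgroup in the defining filter fixes it pointwise.

### LW does not imply KM

Consider the basic Fraenkel model, given by a countably infinite set of atoms, all permutations, and finite supports. It is well known to satisfy LW. Indeed, let a linear order $L$ have support $S$. A transposition of atoms outside $S$ induces an automorphism of $L$ whose square is the identity, so it acts trivially. Every permutation fixing $S$ pointwise agrees, on a support of any given element of $L$, with a product of such transpositions. So it fixes $L$ pointwise.

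The set of atoms is not well-orderable in this model. It is tame: if an ordinal-indexed family of finite sets of atoms has support $S$, then all its members lie in $S$, so its union is finite. By Proposition 4.2, KM fails.

### HB + KM does not imply MC

The following lemma holds in ZFA and limits the compact convex sets a model can contain.

**Lemma 6.1.** Let $K$ be a compact convex subset of a locally convex space. Every sequence $(F_n)_{n<\omega}$ of nonempty finite subsets of $K$ has a choice function.

*Proof.* Let $a\ne b$ in $K$. If the sets $(1-\frac1m)a+\frac1mK$ and $(1-\frac1m)b+\frac1mK$ meet, then $(m-1)(a-b)\in K-K$. This fails for all large $m$, since some continuous seminorm is positive at $a-b$, and that seminorm is bounded on $K$.

Let $m_n\ge2$ be least such that the maps

$$h_{n,a}:K\to K,\qquad h_{n,a}(x)=\Bigl(1-\frac1{m_n}\Bigr)a+\frac1{m_n}x\qquad(a\in F_n)$$

have pairwise disjoint images. These maps are continuous and injective. For $s\in\prod_{k<n}F_k$, put

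$$K_s=h_{0,s_0}\circ\dots\circ h_{n-1,s_{n-1}}(K).$$

For fixed $n$, these are finitely many pairwise disjoint nonempty compact sets. If $t$ extends $s$, then $K_t\subseteq K_s$. The closed sets $\bigcup_{|s|=n}K_s$ therefore decrease with $n$, and they have a common point $z$. For each $n$ there is a unique $s$ of length $n$ with $z\in K_s$. These sequences extend one another, and their union is a choice function. ∎

Work in a model $V$ of ZFA + AC with atoms $a_{n,0},a_{n,1}$ for $n<\omega$. Let $\tau_n$ transpose $a_{n,0}$ and $a_{n,1}$. Let $G$ be the abelian group of *finite* products of the $\tau_n$. Consider the summable ideal

$$\mathcal I=\Bigl\{S\subseteq\omega:\sum_{n\in S}\frac1{n+1}<\infty\Bigr\}.$$

It contains the finite sets and has two further properties.

- **(I1)** Given $S_n\in\mathcal I$ for $n<\omega$, there is $S\in\mathcal I$ with every $S_n\setminus S$ finite. To see this, take the union of tails of the $S_n$ having weights below $2^{-n}$.
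- **(I2)** Each $T\in\mathcal I$ is disjoint from some infinite member of $\mathcal I$. To see this, take a sufficiently sparse infinite subset of $\omega\setminus T$.

For $S\in\mathcal I$, let $G_S$ be generated by $\{\tau_n:n\notin S\}$. Say that $S$ *supports* an object if $G_S$ fixes it. The subgroups $G_S$ generate a normal filter. Let $N$ be the resulting permutation model.

**MC fails in $N$.** For infinite $S\in\mathcal I$, let $O_S$ be the $G$-orbit of the set $\{a_{n,0}:n\in S\}$. Each $O_S$ is infinite and $G$-invariant, and its members are supported by $S$. So the family of these orbits belongs to $N$.

Suppose that a multiple choice function for this family has support $T$. By (I2), take an infinite $S\in\mathcal I$ disjoint from $T$. Then $G_T$ acts transitively on $O_S$, so it cannot preserve a nonempty finite subset of $O_S$. This is a contradiction.

**KM holds in $N$.** In $N$, let $K$ be a nonempty compact convex subset of a locally convex space $E$. Let $U\in\mathcal I$ support $K$ and $E$ with its operations and topology. We first show that some $G_T$ fixes $K$ pointwise.

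Put

$$D=\{n\notin U:\tau_n\text{ moves some point of }K\}.$$

In $V$, choose for each $n\in D$ a point $x_n\in K$ moved by $\tau_n$, and a support $S_n$ of $x_n$. By (I1), there is $S\in\mathcal I$ containing $U$ with every $S_n\setminus S$ finite. The $G_S$-orbit $F_n$ of $x_n$ is a subset of $K$ with at most $2^{|S_n\setminus S|}$ elements. The family $(F_n)_{n\in D}$ is supported by $S$, so it belongs to $N$.

By Lemma 6.1 in $N$, this family has a choice function $c\in N$. (If $D$ is finite, this is trivial.) Let $T\supseteq U$ be a support of $c$. For $n\in D$, write $c(n)=gx_n$ with $g\in G_S$. Since $G$ is abelian,

$$\tau_n(c(n))=g\tau_nx_n\ne gx_n=c(n).$$

But $G_T$ fixes $c(n)$, so $n\in T$. Hence $D\subseteq T$, and $G_T$ fixes $K$ pointwise.

It follows that all subsets of $K$ in $V$, and all families of such subsets, belong to $N$. The models $N$ and $V$ have the same reals. The open subsets of $E$ in $N$ form a base for a Hausdorff locally convex topology on $E$ in $V$. The induced topology on $K$ is the same in both models, with the same open covers. So $K$ is compact in $V$. By the classical Krein–Milman theorem in $V$, it has an extreme point, and this point is also extreme in $N$.

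**HB holds in $N$.** We use the familiar averaging argument; compare [12]. In $N$, let $p$ be a sublinear functional on $E$, and let $f\le p$ be a linear functional on a subspace. Let $S$ support these data.

In $V$, the linear extensions of $f$ dominated by $p$ form a nonempty compact convex subset of $\mathbb R^E$. The abelian group $G_S$ acts on it by continuous affine maps. By the Markov–Kakutani theorem, this action has a common fixed point. That extension is supported by $S$, so it belongs to $N$. ∎

## 7. Proof of Theorem D

### From dependent choice to extreme points

The argument is a special case of the Borwein–Preiss variational method [3]. Let $K$ be a nonempty closed bounded convex subset of a Hilbert space. Put $g_0(x)=\|x\|^2$. By DC, applied to the finite initial segments of the construction, there are points $x_n\in K$ such that

$$g_n(x_n)\ge s_n-8^{-n},\qquad\text{where } s_n=\sup_Kg_n\ \text{ and }\ g_{n+1}(x)=g_n(x)-2^{-n-2}\|x-x_n\|^2.$$

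Since $s_{n+1}\ge g_{n+1}(x_n)\ge s_n-8^{-n}$, we have

$$s_n-2\cdot8^{-n}\le g_{n+1}(x_{n+1})\le s_n-2^{-n-2}\|x_{n+1}-x_n\|^2.$$

Thus $\|x_{n+1}-x_n\|^2\le8\cdot4^{-n}$, and $(x_n)$ converges to some $z\in K$. The functions $g_n$ converge uniformly on $K$ to a continuous function $g$, and

$$g(z)=\lim g_n(x_n)=\lim s_n=\sup_Kg.$$

If $z\pm v\in K$, the parallelogram law and $\sum_n2^{-n-2}=\frac12$ give

$$\tfrac12\bigl(g(z+v)+g(z-v)\bigr)=g(z)+\tfrac12\|v\|^2.$$

Hence $v=0$, and $z$ is extreme.

For $\ell^2(\mathbb R)$, the principle $\mathrm{DC}_{\mathbb R}$ suffices. The support of a vector has a canonical enumeration, by decreasing absolute value of the entries, with ties broken by the order of $\mathbb R$. Each vector is thus coded by a finite or infinite sequence of pairs of reals. So the set of finite sequences of vectors injects into $\mathbb R$, and $\mathrm{DC}_{\mathbb R}$ yields the sequence $(x_n)$ above.

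It remains to check under $\mathrm{DC}_{\mathbb R}$ that a weakly compact set $K\subseteq\ell^2(\mathbb R)$ is closed and bounded. It is weakly closed, hence closed. If it were unbounded, we could choose $y_n\in K$ with $\|y_n\|\ge n$. Their canonically enumerated supports have a countable union $J$. The uniform boundedness principle holds in ZF for the separable space $\ell^2(J)$. It gives a vector $y$ with $\langle y_n,y\rangle$ unbounded, contradicting weak compactness.

### From extreme points to dependent choice

Consider (1) with blocks $(I_n)_{n<\omega}$. Define a linear homeomorphism $\Phi$ of $\mathbb R^I$ by

$$\Phi(x)_i=2^{-n}x_i\qquad(i\in I_n).$$

If $C\subseteq P$ is closed and convex, then $\Phi(C)$ is a closed convex subset of the ball of radius $2$ in $\ell^2(I)$. The extreme points of $C$ and $\Phi(C)$ correspond.

If $I$ injects into $\mathbb R$, then $C$ is compact by Proposition 3.2. The weak and product topologies agree on bounded subsets of $\ell^2(\mathbb R)$. So in this case $\Phi(C)$, extended by zero, is a weakly compact subset of $\ell^2(\mathbb R)$.

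Consequently, the extreme point hypothesis in part 1 gives an extreme point of every nonempty closed convex $C\subseteq P$. The hypothesis in part 2 does so whenever $I$ injects into $\mathbb R$. In part 1, taking $C=P$ and using Lemma 5.2 gives countable choice.

Let $\mathrel{\triangleleft}$ be a relation on a nonempty set $X$ such that every $a\in X$ has some $b$ with $a\mathrel{\triangleleft}b$. In part 2, $X=\mathbb R$. Let $T$ be the tree of finite sequences $a_0\mathrel{\triangleleft}a_1\mathrel{\triangleleft}\dots\mathrel{\triangleleft}a_{n-1}$, ordered by extension. Take its levels as blocks, and put

$$C=\Bigl\{x\in\mathbb R^T:\sum_{t\in W}|x_t|\le1\text{ for every finite antichain }W\subseteq T\Bigr\}.$$

This is a signed, infinite analogue of the graph polytopes studied in [4]. Each level is an antichain, so $C$ is a nonempty closed convex subset of $P$. In part 2, $T$ injects into $\mathbb R$. So in both parts $C$ has an extreme point $x$.

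Let $S=\{t:x_t\ne0\}$. Since $\pm e_t\in C$ for every $t$, the point $0$ is not extreme, and so $S\neq\emptyset$.

We claim that each $t\in S$ has a proper extension in $S$. Suppose that $t\in S$ has none, and let $u\in T$ properly extend $t$. Then $x_u=0$. Let $W$ be a finite antichain containing $u$. No element of $W\cap S$ is an initial segment of $t$, including $t$ itself, since it would be comparable with $u$. No element of $W\cap S$ properly extends $t$, by assumption. So $t\notin W$, and $(W\cap S)\cup\{t\}$ is an antichain. Therefore

$$|x_t|+\sum_{w\in W}|x_w|\le1.$$

Antichains not containing $u$ are unaffected by a change at $u$. Hence $x\pm|x_t|e_u\in C$, contradicting extremality. This proves the claim.

The set $S$ is the union of the finite sets $\{t:|t|\le m,\ |x_t|\ge1/m\}$ for $m\ge1$. It is therefore well-orderable, by countable choice in part 1 and by Lemma 2.1 in part 2. Using a well-order of $S$ and the claim, we construct a strictly increasing sequence of nodes of $S$. Its union is an infinite sequence $a_0\mathrel{\triangleleft}a_1\mathrel{\triangleleft}\cdots$, as required. ∎
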